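\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Large values of the zeta-function]{Large values of the Riemann zeta-function \\ beyond the resonance method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditional lower bounds for the maximum of $|\zeta(\sigma+it)|$ over $1\le t\le T$, for every fixed $1/2<\sigma\le 1$. On the $1$-line we obtain $e^{\gamma}(\log\log T+\log\log\log T-0.55)$, where the previous constant was about $-1.33$ and the conjectured one is about $-0.09$. For $1/2<\sigma<1$ we show that the square of the maximum exceeds the largest GCD sum of size $T$ raised to a power greater than $1$. Thus the resonance method does not give the true constant on any of these lines. The proofs use resonators whose coefficients are non-commuting matrices.
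\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the maxima
\[
Z_\sigma(T)=\max_{1\le t\le T}|\zeta(\sigma+it)|
\]
of the Riemann zeta-function, where $1/2<\sigma\le1$ is fixed and $T\to\infty$. We write $\log_j$ for the $j$-fold iterated logarithm and $\gamma$ for Euler's constant, and we put
\[
V(T)=\frac{(\log T)^{1-\sigma}}{(\log_2T)^{\sigma}}.
\]

Treating the numbers $p^{it}$ as independent random variables leads to precise conjectures. To state them, for a function $\psi$ on $(0,\infty)$ set
\begin{align*}
c[\psi]&=1+\int_0^\infty\Big(\psi(1/u)-\frac{\mathbf 1_{u\le1}}{u}\Big)\,du,\\
\nu_\sigma[\psi]&=\frac{1}{\sigma^\sigma(1-\sigma)^{1-\sigma}}\Big(\int_0^\infty\psi(u^{-\sigma})\,du\Big)^{\sigma},
\end{align*}
and let $I_0(\beta)=\frac1{2\pi}\int_0^{2\pi}e^{\beta\cos\alpha}\,d\alpha$. The conjecture of Granville and Soundararajan \cite{GS} predicts that
\begin{equation}\label{conj1}
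Z_1(T)=e^{\gamma}\big(\log_2T+\log_3T+c[\log I_0]+o(1)\big),
\end{equation}
where $c[\log I_0]\approx-0.09$. For $1/2<\sigma<1$, Montgomery \cite{Mo} conjectured that $\log Z_\sigma(T)\asymp V(T)$, and the work of Lamzouri \cite{La} suggests that
\begin{equation}\label{conj2}
\log Z_\sigma(T)\sim\nu_\sigma[\log I_0]\,V(T).
\end{equation}

\smallskip

On the $1$-line, Levinson \cite{Le} showed that $Z_1(T)\ge e^\gamma\log_2T-O(1)$. Granville and Soundararajan came within $O(\log_4T)$ of the lower bound in \eqref{conj1}, and Aistleitner, Mahatab, and Munsch \cite{AMM} came within $O(1)$. The best constant that we know of is $-1-\log\log4=-1.32\ldots$. It was obtained by Dong and Wei \cite{DW}, and earlier for $L(1,\chi)$ by Aistleitner, Mahatab, Munsch, and Peyrot \cite{AMMP}.

\smallskip

Inside the strip, Montgomery proved that $\log Z_\sigma(T)\gg V(T)$. The constant was improved by Aistleitner \cite{A}, by Bondarenko and Seip \cite{BS2}, whose constant is at least $1/(2-2\sigma)$, and, for $\sigma$ near $1/2$, by Dong and Wei \cite{DW}.

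\smallskip

The recent results come from the resonance method of Voronin \cite{V}, Soundararajan \cite{So}, and Hilberdink \cite{Hi}, in the version with long resonators introduced in \cite{A}. The same is true of the records on the critical line \cite{BS1,BT}. The method produces lower bounds for $Z_\sigma(T)^2$ that are essentially at most $\Gamma_\sigma(T)$, where
\[
\Gamma_\sigma(M)=\sup\sum_{m,n}r(m)r(n)\Big(\frac{(m,n)}{[m,n]}\Big)^{\sigma}.
\]
Here the supremum is over all $r:\mathbb N\to[0,\infty)$ with $\sum r(n)^2=1$ that are supported on at most $M$ integers. Aistleitner, Berkes, and Seip \cite{ABS} proved that $\log\Gamma_\sigma(T)\asymp V(T)$ for $1/2<\sigma<1$, which is exactly the order in Montgomery's conjecture. This raises the question of whether GCD sums account for the full size of $\zeta(\sigma+it)$, in the sense that $2\log Z_\sigma(T)\sim\log\Gamma_\sigma(T)$. We prove that they do not, for any $\sigma$ in this range. We improve the lower bounds in \eqref{conj1} and \eqref{conj2}, but we do not reach the conjectured constants, and we have nothing new for $\sigma=1/2$.

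\subsection{Main results}
By a \emph{block} we mean a finitely supported sequence $A=(A_j)_{j\in\mathbb Z}$ of positive semidefinite Hermitian matrices, all of the same size, with $\sum_j\tr A_j^2=1$. The block is \emph{scalar} if the matrices have size $1$. With $S(X)=-\tr(X\log X)$, we put
\[
m_k(A)=\sum_j\tr(A_jA_{j+k}),\qquad h(A)=\sum_jS(A_j^2)-S\Big(\sum_jA_j^2\Big).
\]
Note that $0\le m_k(A)\le1$. For $\beta>0$ define
\[
\phi(\beta)=\sup_A\big(\beta\,m_1(A)-h(A)\big),
\]
and let $\phi_1(\beta)$ be the same supremum taken over scalar blocks. Our first two theorems say that the lower bounds in \eqref{conj1} and \eqref{conj2} hold with $\phi$ in place of $\log I_0$.

\begin{thm}\label{thm1}
Let $0\le\kappa<1$ be fixed. Then
\[
\max_{T^\kappa\le t\le T}|\zeta(1+it)|\ge e^\gamma\big(\log_2T+\log_3T+\log(1-\kappa)+c[\phi]+o(1)\big),
\]
and $c[\phi]>-0.55$. As $q\to\infty$ through the primes, we also have
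\[
\max_{\substack{\chi \bmod q\\ \chi\ne\chi_0}}|L(1,\chi)|\ge e^\gamma\big(\log_2q+\log_3q+c[\phi]+o(1)\big).
\]
\end{thm}

\begin{thm}\label{thm2}
Let $1/2<\sigma<1$ and $0\le\kappa<1$ be fixed. Then
\[
\max_{T^\kappa\le t\le T}\log|\zeta(\sigma+it)|\ge\big((1-\kappa)^{1-\sigma}\nu_\sigma[\phi]+o(1)\big)V(T),
\]
and
\[
\nu_\sigma[\phi]>\frac{e^{-0.55(1-\sigma)}}{1-\sigma}>\frac{3}{4(1-\sigma)}.
\]
\end{thm}

\subsection{Comparison with GCD sums}
The numerical bounds above are obtained from scalar blocks. The point of allowing matrices is that $\phi$ is strictly larger than $\phi_1$, while $\phi_1$ controls every GCD sum, whether or not the weight $r$ is multiplicative. This answers the question raised above.

\begin{thm}\label{thm3}
For every $1/2<\sigma<1$ there is a $\delta>0$ such that
\[
Z_\sigma(T)^2\ge\Gamma_\sigma(T)^{1+\delta}
\]
for all large $T$.
\end{thm}

\subsection{Overview of the paper}
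We look for two points $t,t'$ in a given set such that the vectors $(p^{it})_p$ and $(p^{it'})_p$ are close, and then we evaluate $\zeta(s)$ at height $t-t'$. This is the problem of bounding the size of an error-correcting code. From this point of view the resonance method corresponds to the first bound of McEliece, Rodemich, Rumsey, and Welch \cite{MRRW}, in the spectral form given by Friedman and Tillich \cite{FT}. That bound was recently improved in \cite{OAI}. Alrabiah and Guruswami \cite{AG} derived such improvements by applying the square-root measurement of quantum information theory \cite{HW} to mixed states. The use of mixed states is their idea, and our Theorem \ref{key} is an analogue of their criterion for multiplicative characters. We prove it directly from two trace inequalities. It controls all integers $n$ at once and saves a power on the diagonal, and for these reasons we need no information about the zeros of $\zeta(s)$.

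\smallskip

Section \ref{first} contains the basic properties of $\phi$ and the statements of three propositions. We prove Theorem \ref{key} in Section \ref{ineq} and the propositions in Section \ref{props}. Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3} are deduced in Section \ref{proofs}. Implied constants may depend on $\sigma$, $\kappa$, and $\varepsilon$.

\section{First steps}\label{first}
The \emph{flat block} of length $N$ is the scalar block with $N$ consecutive entries equal to $N^{-1/2}$. It has $m_k\ge1-k/N$ for $k\ge0$, and $h=\log N$.

\begin{lem}\label{basic}
Every block satisfies $h(A)\ge0$. For $\beta>0$ we have $\phi_1(\beta)>0$ and
\[
\beta-1-\log(1+\beta)\le\phi_1(\beta)\le\phi(\beta)\le\log I_0(\beta)\le\min\{\beta,\beta^2/4\}.
\]
In particular, the integrals defining $c[\psi]$ and $\nu_\sigma[\psi]$ converge for $\psi=\phi,\phi_1$ and $1/2<\sigma<1$.
\end{lem}

\begin{proof}
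The first inequality in the display follows from the flat block of length $\lceil\beta\rceil$, and the last one is standard. The scalar block proportional to $(1,k,1)$ has $m_1\sim2/k$ and $h\ll k^{-2}\log k$ as $k\to\infty$, so $\phi_1(\beta)>0$.

For the rest we use Holevo's theorem \cite{Ho}. It states that if one of $N$ density matrices $\rho_\alpha$ is chosen uniformly at random and measured, then the mutual information between $\alpha$ and the outcome is at most $S(N^{-1}\sum\rho_\alpha)-N^{-1}\sum S(\rho_\alpha)$. Let $\alpha$ run over the multiples of $2\pi/N$ modulo $2\pi$, with $N$ large. Define linear maps
\[
U_\alpha x=(e^{ij\alpha}A_jx)_j,\qquad W_\alpha x=(e^{ij\alpha}x)_j,
\]
where $j$ runs over the support of $A$. Each $\rho_\alpha=U_\alpha U_\alpha^*$ has entropy $S(\sum A_j^2)$, and the mean of the $\rho_\alpha$ is $\bigoplus A_j^2$. The operators $N^{-1}W_\alpha W_\alpha^*$ sum to the identity, so they form a measurement. In the state $\rho_\alpha$ it has outcome $\alpha'$ with probability $K(\alpha-\alpha')/N$, where
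\[
K(\alpha)=\sum_{k\in\mathbb Z}m_k(A)e^{ik\alpha}\ge0.
\]
Letting $N\to\infty$ gives $h(A)\ge\int K\log K\ge0$, where the integrals are with respect to $d\alpha/2\pi$. Since $\int K=1$ and $\int K\cos\alpha=m_1(A)$, Jensen's inequality yields
\[
\beta m_1(A)-h(A)\le\int K\log\frac{e^{\beta\cos\alpha}}{K}\le\log I_0(\beta).\qedhere
\]
\end{proof}

\begin{lem}\label{strict}
We have $\phi(\beta)>\phi_1(\beta)$ for every $\beta>0$. Consequently $c[\phi]>c[\phi_1]$, and $\nu_\sigma[\phi]>\nu_\sigma[\phi_1]$ for $1/2<\sigma<1$.
\end{lem}

\begin{proof}
Let $a$ be a scalar block with $\beta m_1(a)-h(a)\ge\phi_1(\beta)/2$. Then $m_1(a)\ge\mu$, where $\mu=\phi_1(\beta)/(2\beta)>0$. If $w=\sum_{j\text{ even}}a_j^2$, then $m_1(a)\le2\sqrt{w(1-w)}$ by Cauchy's inequality, so $w(1-w)\ge\mu^2/4$.

For $0<s<1$, take orthogonal projections $E_0,E_1$ of rank one on $\mathbb C^2$ with $\tr(E_0E_1)=1-s$, and put $A_j=a_jE_{j\bmod2}$. Then
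\[
m_1(A)=(1-s)m_1(a),\qquad h(A)=h(a)-S\big(wE_0+(1-w)E_1\big).
\]
The matrix $wE_0+(1-w)E_1$ has trace $1$ and determinant $w(1-w)s$. Its smaller eigenvalue therefore lies between $x=\mu^2s/4$ and $1/2$, and its entropy is at least $x\log(1/x)$. Taking the supremum over $a$, we get
\[
\phi(\beta)\ge\phi_1(\beta)+\frac{\mu^2s}{4}\log\frac{4}{\mu^2s}-\beta s.
\]
This exceeds $\phi_1(\beta)$ when $s$ is small.
\end{proof}

We also need a perturbation of $h$. For $0<\theta<1/2$, define $a>2>b>1$ by $1/a=1/2-\theta$ and $1/b=1/2+\theta$, and define $h_\theta(A)$ by
\begin{equation}\label{htheta}
e^{\theta h_\theta(A)}=\Big(\tr\Big[\Big(\sum_jA_j^2\Big)^{a/2}\Big]\Big)^{1/a}\Big(\sum_j\tr A_j^{b}\Big)^{1/b}.
\end{equation}
Differentiating the logarithm of the right-hand side at $\theta=0$ shows that $h_\theta(A)\to h(A)$ as $\theta\to0$. The flat block of length $N$ has $h_\theta=\log N$ for every $\theta$.

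\smallskip

A \emph{system} $\mathcal A$ is a choice of a block $A^{(p)}$ for each prime $p$ in a finite set $\mathcal P$. We put $h_\theta(\mathcal A)=\sum_{p\in\mathcal P}h_\theta(A^{(p)})$. We let $f=f_{\mathcal A}$ be the multiplicative function given, for $k\ge1$, by
\[
f(p^k)=\begin{cases}m_k(A^{(p)}),&\text{if }p\in\mathcal P,\\ 0,&\text{otherwise.}\end{cases}
\]
The next three propositions are proved in Section \ref{props}.

\begin{prop}\label{choice}
Let $1/2<\sigma\le1$ and $\varepsilon>0$. There are $\theta\in(0,1/2)$ and $\delta>0$ such that, for all large $M$, there is a system $\mathcal A$ on primes $p\ll\log M\log_2M$ with $h_\theta(\mathcal A)\le(1-\delta)\log M$ and
\begin{align*}
\sum_p\frac{f(p)}{p^\sigma}&\ge\big(\nu_\sigma[\phi]-\varepsilon\big)V(M)&&\text{if }\sigma<1,\\
\sum_n\frac{f(n)}{n}&\ge e^\gamma\big(\log_2M+\log_3M+c[\phi]-\varepsilon\big)&&\text{if }\sigma=1.
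\end{align*}
\end{prop}

\begin{prop}\label{numerics}
We have $c[\phi_1]>-0.55$, and $\nu_\sigma[\phi_1]>e^{-0.55(1-\sigma)}/(1-\sigma)$ for $1/2<\sigma<1$.
\end{prop}

\begin{prop}\label{gcd}
For $1/2<\sigma<1$ we have $\log\Gamma_\sigma(M)\le(2\nu_\sigma[\phi_1]+o(1))V(M)$.
\end{prop}

\section{An inequality for families of characters}\label{ineq}
In this section a character is any homomorphism from the multiplicative group $\mathbb Q_{>0}$ to the unit circle. The following theorem needs no orthogonality between the characters.

\begin{thm}\label{key}
Let $\mathcal A$ be a system, let $0<\theta<1/2$, and let $\chi_1,\dots,\chi_M$ be characters, with $M\ge2$. If $c_n\ge0$ and $\sum c_n<\infty$, then
\[
\max_{j\ne k}\Big|\sum_{n\ge1}c_n\chi_j(n)\overline{\chi_k(n)}\Big|\ \ge\ \sum_{n\ge1}c_nf(n)-\Big(\frac{e^{h_\theta(\mathcal A)}}{M}\Big)^{\theta}\sum_{n\ge1}c_n.
\]
\end{thm}

We use two known trace inequalities. The first follows, by homogeneity, from the joint concavity of $(X,Y)\mapsto\tr(X^{1/2}Y^{1/2})$, which is the Wigner--Yanase case of Lieb's theorem \cite{Li}. The second is due to McCarthy \cite{Mc}.

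\begin{lem}\label{traces}
Let $X_r,Y_r$ be finitely many positive semidefinite matrices of the same size, and let $0<s\le1$. Then
\begin{align}
\tr\Big[\Big(\sum_rX_r\Big)^{1/2}\Big(\sum_rY_r\Big)^{1/2}\Big]&\ge\sum_r\tr\big(X_r^{1/2}Y_r^{1/2}\big),\label{lieb}\\
\tr\Big[\Big(\sum_rX_r\Big)^s\Big]&\le\sum_r\tr X_r^s.\label{mcc}
\end{align}
\end{lem}

\begin{proof}[Proof of Theorem \ref{key}]
For $r=\prod_{p\in\mathcal P}p^{j_p}$, with $j_p\in\mathbb Z$, put $A_r=\bigotimes_{p\in\mathcal P}A^{(p)}_{j_p}$. For all other $r\in\mathbb Q_{>0}$ put $A_r=0$. Then
\[
\sum_r\tr A_r^2=1,\qquad\sum_r\tr(A_{r/n}A_r)=f(n).
\]
Let $w_r=M^{-1/2}(\chi_j(r))_{j\le M}$, which is a unit column vector, and set
\[
G=\sum_rw_rw_r^*\otimes A_r^2,\qquad X=G^{1/2}.
\]
We view $X$ as an $M\times M$ array of matrices $X_{jk}$, so that $X_{kj}=X_{jk}^*$, and we define
\[
P_{jk}=\tr(X_{jk}X_{jk}^*)\ge0.
\]
These numbers sum to $\tr G=1$.

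Fix $n\ge1$ and let $D$ be the unitary matrix $\operatorname{diag}(\chi_j(n))\otimes I$. Then $DXD^*$ is the positive square root of
\[
DGD^*=\sum_rw_{rn}w_{rn}^*\otimes A_r^2=\sum_rw_rw_r^*\otimes A_{r/n}^2.
\]
Each $w_rw_r^*$ is a projection of rank one, so \eqref{lieb} gives
\begin{equation}\label{corr}
\sum_{j,k}P_{jk}\,\chi_j(n)\overline{\chi_k(n)}=\tr(DXD^*X)\ge\sum_r\tr(A_{r/n}A_r)=f(n).
\end{equation}

Next we bound the diagonal. This step is a strong converse of the kind proved by Ogawa and Nagaoka \cite{ON}. Let $B=\bigoplus_jX_{jj}$ and $Q=\sum_rA_r^2$, and let $a,b$ be as in \eqref{htheta}. By H\"older's inequality for Schatten norms,
\[
\sum_jP_{jj}=\tr(BX)\le(\tr B^a)^{1/a}(\tr X^b)^{1/b}.
\]
In the positive semidefinite order we have
\[
X_{jj}^2\le\sum_kX_{jk}X_{jk}^*=G_{jj}=Q/M.
\]
Comparing eigenvalues, we find that $\tr B^a\le M^{1-a/2}\tr Q^{a/2}$. Since $b/2<1$, \eqref{mcc} gives $\tr X^b=\tr G^{b/2}\le\sum_r\tr A_r^b$. Both $\tr Q^{a/2}$ and $\sum_r\tr A_r^b$ factor over the primes in $\mathcal P$. Hence
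\begin{equation}\label{diag}
\sum_jP_{jj}\le M^{-\theta}e^{\theta h_\theta(\mathcal A)}.
\end{equation}

Now multiply \eqref{corr} by $c_n$ and sum over $n$. The terms with $j=k$ contribute $\sum_jP_{jj}\sum_nc_n$, and the other weights $P_{jk}$ have sum at most $1$. The theorem follows from \eqref{diag}.
\end{proof}

\section{Proofs of Propositions \ref{choice}, \ref{numerics}, and \ref{gcd}}\label{props}

\begin{proof}[Proof of Proposition \ref{choice}]
Let $\eta>0$ be small. Choose $0<u_0<1<U$ such that $u_0\log(2e/u_0)\le\eta$, and such that restricting the integral in the definition of $\nu_\sigma[\phi]$ (or of $c[\phi]$, if $\sigma=1$) to $(u_0,U]$ changes it by at most $\eta$.

The functions $\beta\mapsto\beta m_1(A)-h(A)$ are $1$-Lipschitz, and so is $\phi$. Divide $(u_0,U]$ into finitely many short intervals and choose a nearly optimal block on each. This gives a step function $u\mapsto A(u)$ such that
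\[
J=\int_{u_0}^Um_1(A(u))\,\frac{du}{u^\sigma}\qquad\text{and}\qquad H=\int_{u_0}^Uh(A(u))\,du\ge0
\]
satisfy
\begin{equation}\label{JH}
J-H\ge\int_{u_0}^U\phi(u^{-\sigma})\,du-\eta.
\end{equation}
Only finitely many blocks occur, so we can fix $\theta$ with $\int_{u_0}^Uh_\theta(A(u))\,du\le H+\eta$. Put
\[
H'=H+3\eta,\qquad Y=\frac{\log M\log_2M}{H'}.
\]
For $u_0Y<p\le UY$ we take $A^{(p)}=A(p/Y)$. For $p\le u_0Y$ we take the flat block of length $N_p=\lceil Y/p\rceil$. By the prime number theorem,
\[
\sum_{p\le u_0Y}\log N_p\le\sum_{p\le u_0Y}\log\frac{2Y}p\sim u_0\log\Big(\frac{2e}{u_0}\Big)\frac{Y}{\log Y},
\]
and therefore
\[
h_\theta(\mathcal A)\le\big(H+2\eta+o(1)\big)\frac Y{\log Y}=\Big(\frac{H+2\eta}{H+3\eta}+o(1)\Big)\log M.
\]
This proves the first assertion.

\smallskip

Suppose that $\sigma<1$, and write $\Phi=\int_0^\infty\phi(u^{-\sigma})\,du>0$. The prime number theorem gives
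\[
\sum_p\frac{f(p)}{p^\sigma}\ge(J+o(1))\frac{Y^{1-\sigma}}{\log Y}=\big(J\,(H')^{\sigma-1}+o(1)\big)V(M).
\]
By \eqref{JH} and the weighted inequality of arithmetic and geometric means,
\[
J\ge(\Phi-5\eta)+H'\ge\Big(\frac{\Phi-5\eta}{\sigma}\Big)^{\sigma}\Big(\frac{H'}{1-\sigma}\Big)^{1-\sigma}.
\]
Thus $J\,(H')^{\sigma-1}>\nu_\sigma[\phi]-\varepsilon$ when $\eta$ is small enough.

\smallskip

Suppose now that $\sigma=1$. For $p\le u_0Y$ we have
\[
\sum_{k\ge0}\frac{f(p^k)}{p^k}\ge\sum_{k\ge0}\frac{1-k/N_p}{p^k}=\Big(1-\frac1p\Big)^{-1}\Big(1-\frac1{N_p(p-1)}\Big)\ge\Big(1-\frac1p\Big)^{-1}\Big(1-\frac2Y\Big).
\]
For the other primes the Euler factor is at least $1+f(p)/p$. The prime number theorem with its classical error term gives
\[
\prod_{p\le u_0Y}\Big(1-\frac1p\Big)^{-1}=e^\gamma\log(u_0Y)+o(1),\qquad\sum_{u_0Y<p\le UY}\frac{f(p)}p=\frac{J+o(1)}{\log Y}.
\]
It follows that
\[
\sum_n\frac{f(n)}n\ge e^\gamma\big(\log Y+\log u_0+J-2u_0+o(1)\big).
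\]
By \eqref{JH} we have $J+\log u_0\ge H+c[\phi]-1-2\eta$. Since $\log H'\le H'-1$, we also have
\[
\log Y\ge\log_2M+\log_3M+1-H-3\eta.
\]
As $u_0\le\eta$, the sum is at least $e^\gamma(\log_2M+\log_3M+c[\phi]-7\eta+o(1))$, and it suffices to take $\eta<\varepsilon/7$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{numerics}]
We first describe scalar blocks with $m_1$ near $1$. Given $3/4\le x<1$, put $v=1/(8\log(1/x))>2/5$ and
\[
a_j=F^{-1/2}e^{-(j-1/4)^2/4v},\qquad F=\sum_{j\in\mathbb Z}e^{-(j-1/4)^2/2v}.
\]
Since $a_ja_{j+1}=F^{-1}e^{-1/8v}e^{-(j+1/4)^2/2v}$, we have $\sum a_ja_{j+1}=x$. Poisson summation gives $F=\sqrt{2\pi v}\,\sum_{l\in\mathbb Z}(-1)^le^{-8\pi^2vl^2}$. As $8\pi^2v>31$, we obtain
\[
-\sum_ja_j^2\log a_j^2=\log F+v\frac{d}{dv}\log F\le g(x),\qquad g(x)=\frac12\log\frac{\pi e}{4\log(1/x)}+10^{-6}.
\]
Truncating and renormalizing the sequence, we deduce that
\begin{equation}\label{gauss}
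\phi_1(\beta)\ge\beta x-g(x)\qquad(3/4\le x<1).
\end{equation}

In each of the first seven rows of the following table, the scalar block proportional to the given vector has $m_1\ge x_i$ and $h\le y_i$. In the last row we have $g(x_8)\le y_8$. We set $x_0=y_0=0$ and $s_i=(y_i-y_{i-1})/(x_i-x_{i-1})$. The last two columns are rounded.
\[
\begin{array}{c|c|c|c|c|r}
i&\text{vector}&x_i&y_i&s_i&(x_i-x_{i-1})\log s_i\\\hline
1&(1,100,1)&0.0199&0.0021&0.106&-0.0448\\
2&(1,30,1)&0.0665&0.0174&0.328&-0.0519\\
3&(1,14,1)&0.1414&0.0635&0.615&-0.0364\\
4&(1,8,1)&0.2424&0.1569&0.925&-0.0079\\
5&(1,14,72,14,1)&0.3664&0.3066&1.207&0.0234\\
6&(1,9,32,9,1)&0.5000&0.5063&1.495&0.0537\\
7&(1,6,15,6,1)&0.6421&0.7620&1.799&0.0835\\
8&&0.7500&1.0023&2.227&0.0864
\end{array}
\]
Define a nondecreasing function $s$ on $(0,1)$ by
\[
s(x)=\begin{cases}s_i,&\text{if }x_{i-1}<x\le x_i,\\[2pt] \dfrac{1+x}{4x(1-x)},&\text{if }3/4<x<1.\end{cases}
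\]
Since $\log(1/x)\ge2(1-x)/(1+x)$, we have $g'\le s$ on $(3/4,1)$. The table and \eqref{gauss} now show that $\phi_1(\beta)\ge\beta x-\int_0^xs$ for $x=x_i$ and for $3/4\le x<1$. By linearity this holds for all $x\in[0,1)$. Maximizing over $x$ gives
\[
\phi_1(\beta)\ge\int_0^1\max\{\beta-s(x),0\}\,dx.
\]
We insert this in the definitions and integrate over $u$ first. The result is
\[
c[\phi_1]\ge-\int_0^1\log s(x)\,dx,\qquad\nu_\sigma[\phi_1]\ge\frac1{1-\sigma}\Big(\int_0^1s(x)^{1-1/\sigma}\,dx\Big)^\sigma.
\]
The table gives $\int_0^{3/4}\log s<0.107$, and elementary integration gives $\int_{3/4}^1\log s=0.4412\ldots$. Hence $\int_0^1\log s<0.55$. This proves the first claim, and the second follows by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gcd}]
Write $\nu=\nu_\sigma[\phi_1]$ and $\Phi=\int_0^\infty\phi_1(u^{-\sigma})\,du$. We first show that
\begin{equation}\label{ray}
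\sum_p\frac1{p^{\sigma}}\sum_xr(x)r(px)\le(\nu+o(1))V(M),
\end{equation}
uniformly for $r:\mathbb Q_{>0}\to[0,\infty)$ with $\sum r(x)^2=1$ and support of size at most $M$.

Choose $x$ at random with probability $r(x)^2$. Let $H_p$ be the Shannon entropy of the exponent of $p$ in $x$, conditional on all the other exponents. When the other exponents are fixed, $r$ restricts to a multiple of a scalar block. Averaging over these blocks gives
\[
\beta\sum_xr(x)r(px)\le H_p+\phi_1(\beta)\qquad(\beta>0).
\]
By the chain rule, $\sum_pH_p$ is at most the entropy of $x$, and hence at most $\log M$. We take $\beta=(Y/p)^\sigma$ and sum over $p$, using the prime number theorem and the bound $\phi_1(\beta)\le\min\{\beta,\beta^2/4\}$. This shows that the left-hand side of \eqref{ray} is at most
\[
Y^{-\sigma}\Big(\log M+(\Phi+o(1))\frac Y{\log Y}\Big).
\]
The choice $Y=\frac{\sigma}{(1-\sigma)\Phi}\log M\log_2M$ gives \eqref{ray}.

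\smallskip

Next we use the random model for GCD sums, as Lewko and Radziwi\l\l\ do in \cite{LR}. Let $z(p)$ be independent and uniform on the unit circle, and extend $z$ to a character. Let $r$ be as in the definition of $\Gamma_\sigma(M)$, and put $R=\sum r(n)z(n)$. Then
\[
\zeta(2\sigma)\sum_{m,n}r(m)r(n)\Big(\frac{(m,n)}{[m,n]}\Big)^{\sigma}=\mathbb E\,|R|^2\prod_p\Big|1-\frac{z(p)}{p^\sigma}\Big|^{-2}\ll\mathbb E\,|R|^2e^{2P_1+2P_2}.
\]
Here $P_1$ and $P_2$ are the sums of $p^{-\sigma}\Re z(p)$ over $p\le X$ and $p>X$, respectively, with $X=(\log M)^{2/(2\sigma-1)}$.

We have $\mathbb E|R|^2=1$ and $|R|^2\le M$. Also $\sum_{p>X}p^{-2\sigma}\ll(\log M)^{-2}$, so that
\[
\mathbb E\,e^{4P_2\log M}=\prod_{p>X}I_0(4p^{-\sigma}\log M)\ll1.
\]
By Jensen's inequality,
\begin{equation}\label{P2}
\mathbb E\,|R|^2e^{4P_2}\le\big(\mathbb E\,|R|^2e^{4P_2\log M}\big)^{1/\log M}\ll1.
\end{equation}

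Now let $\ell\ge0$. The functions $R,P_1R,\dots,P_1^\ell R$ lie in the span of at most $M(3X)^\ell$ of the orthonormal functions $z(x)$, $x\in\mathbb Q_{>0}$. Compressed to this span, multiplication by $P_1$ is a symmetric matrix with nonnegative entries. Its norm $\lambda_\ell$ is the maximum of its quadratic form on nonnegative unit vectors. So \eqref{ray} gives, uniformly in $\ell$,
\[
\big|\mathbb E\,|R|^2P_1^\ell\big|\le\lambda_\ell^\ell,\qquad\lambda_\ell\le(\nu+o(1))V\big(M(3X)^\ell\big).
\]
If $\ell\le(\log M)^{3/4}$, then $\lambda_\ell\le(\nu+o(1))V(M)$. For larger $\ell$ we have $\log(M(3X)^\ell)\ll\ell^{4/3}$, and so $\lambda_\ell\ll\ell^{2/3}$. Therefore
\begin{equation}\label{P1}
\mathbb E\,|R|^2e^{4P_1}\le\sum_{\ell\ge0}\frac{(4\lambda_\ell)^\ell}{\ell!}\le e^{(4\nu+o(1))V(M)}+O(1).
\end{equation}
The proposition follows from \eqref{P2}, \eqref{P1}, and Cauchy's inequality.
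\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3}}\label{proofs}
The numerical assertions in Theorems \ref{thm1} and \ref{thm2} follow from Proposition \ref{numerics}, since $\phi\ge\phi_1$ and $e^{-0.275}>3/4$. For the assertions about $\zeta(s)$ we may assume that $\kappa>0$, because the case $\kappa=0$ follows on letting $\kappa\to0$.

Fix $\varepsilon>0$. We shall apply Theorem \ref{key} to the system given by Proposition \ref{choice}, for which
\begin{equation}\label{save}
\Big(\frac{e^{h_\theta(\mathcal A)}}{M}\Big)^\theta\le M^{-\delta\theta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $M=\lfloor T^{1-\kappa}\rfloor$ and $\chi_j(r)=r^{-ijT^\kappa}$. Let $c_n=1/n$ for $n\le T$, and $c_n=0$ otherwise. Since $0\le f\le1$ and the primes in $\mathcal P$ are $O(\log T\log_2T)$, we have
\begin{equation}\label{rankin}
\sum_{n>T}\frac{f(n)}n\le T^{-1/2}\prod_{p\in\mathcal P}\big(1-p^{-1/2}\big)^{-1}=T^{-1/2+o(1)}.
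\end{equation}
Moreover $M^{-\delta\theta}\sum c_n=o(1)$. By Theorem \ref{key}, \eqref{save}, and Proposition \ref{choice}, there is a $t$ with $T^\kappa\le|t|\le T$ and
\[
\Big|\sum_{n\le T}\frac1{n^{1+it}}\Big|\ge e^\gamma\big(\log_2M+\log_3M+c[\phi]-\varepsilon\big)-o(1).
\]
The sum on the left is $\zeta(1+it)+O(T^{-\kappa})$, by \cite[Theorem 4.11]{Ti}. By conjugation we may take $t>0$. Since
\[
\log_2M+\log_3M=\log_2T+\log_3T+\log(1-\kappa)+o(1),
\]
the first bound follows.

For the second bound, let $\chi_1,\dots,\chi_M$ be the $M=q-1$ Dirichlet characters modulo $q$, with the value at the prime $q$ redefined to be $1$. Let $c_n=1/n$ for $n\le q^2$ coprime to $q$, and $c_n=0$ otherwise. If $j\ne k$, then $\chi=\chi_j\overline{\chi_k}$ is non-principal, and partial summation gives $\sum c_n\chi(n)=L(1,\chi)+O(1/q)$. As $q\notin\mathcal P$, the argument of \eqref{rankin} gives $\sum c_nf(n)=\sum f(n)/n+o(1)$. We conclude as before.
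\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $\Lambda=\sqrt{\log T}/\log_2T$, and let
\[
c_n=n^{-\sigma}e^{-(\log n)^2/\Lambda^2},\qquad D(t)=\sum_{n\ge1}c_nn^{-it}.
\]
Termwise integration, followed by a shift of the contour to $\Re w=0$, gives
\begin{align*}
D(t)&=\frac{\Lambda}{2i\sqrt\pi}\int_{2-i\infty}^{2+i\infty}\zeta(\sigma+it+w)e^{\Lambda^2w^2/4}\,dw\\
&=\frac{\Lambda}{2\sqrt\pi}\int_{-\infty}^{\infty}\zeta(\sigma+it+iv)e^{-\Lambda^2v^2/4}\,dv+\sqrt\pi\,\Lambda\,e^{\Lambda^2(1-\sigma-it)^2/4}.
\end{align*}
The Gaussian weight has total mass $1$, and $\zeta(\sigma+iv)\ll1+|v|$. Hence $\sum c_n=D(0)\le T^{o(1)}$. For $2T^\kappa\le|t|\le T/2$, the last term and the range $|v|>\log T$ contribute $o(1)$, so that
\begin{equation}\label{Dt}
|D(t)|\le\max_{T^\kappa\le t'\le T}|\zeta(\sigma+it')|+o(1).
\end{equation}

Let $M=\lfloor T^{1-\kappa}/4\rfloor$ and $\chi_j(r)=r^{-2ijT^\kappa}$. Theorem \ref{key}, \eqref{save}, and \eqref{Dt} give
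\[
\max_{T^\kappa\le t\le T}|\zeta(\sigma+it)|\ge\sum_nc_nf(n)-o(1).
\]
Consider the probability measure on squarefree integers that is proportional to $f(n)n^{-\sigma}$. Under this measure the mean of $\log n$ is at most
\[
\sum_{p\in\mathcal P}\frac{\log p}{p^\sigma}\ll(\log T\log_2T)^{1-\sigma}=o(\Lambda),
\]
because $\sigma>1/2$. By Markov's inequality, at least half of the mass lies on integers with $\log n\le\Lambda$. Therefore
\[
\sum_nc_nf(n)\ge\frac1{2e}\prod_p\Big(1+\frac{f(p)}{p^\sigma}\Big)\gg\exp\Big(\sum_p\frac{f(p)}{p^\sigma}\Big)\ge e^{(\nu_\sigma[\phi]-\varepsilon)V(M)}.
\]
Since $V(M)\sim(1-\kappa)^{1-\sigma}V(T)$ and $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{strict} there is a $\delta>0$ with $(1+\delta)\nu_\sigma[\phi_1]<\nu_\sigma[\phi]$. Theorem \ref{thm2} with $\kappa=0$ and Proposition \ref{gcd} then give
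\[
2\log Z_\sigma(T)\ge\big(2\nu_\sigma[\phi]+o(1)\big)V(T)\ge(1+\delta)\log\Gamma_\sigma(T)
\]
for all large $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} C. Aistleitner, \emph{Lower bounds for the maximum of the Riemann zeta function along vertical lines}, Math. Ann. \textbf{365} (2016), 473--496.

\bibitem{ABS} C. Aistleitner, I. Berkes, and K. Seip, \emph{GCD sums from Poisson integrals and systems of dilated functions}, J. Eur. Math. Soc. \textbf{17} (2015), 1517--1546.

\bibitem{AMM} C. Aistleitner, K. Mahatab, and M. Munsch, \emph{Extreme values of the Riemann zeta function on the $1$-line}, Int. Math. Res. Not. (2019), 6924--6932.

\bibitem{AMMP} C. Aistleitner, K. Mahatab, M. Munsch, and A. Peyrot, \emph{On large values of $L(\sigma,\chi)$}, Q. J. Math. \textbf{70} (2019), 831--848.

\bibitem{AG} O. Alrabiah and V. Guruswami, \emph{Binary code rate bounds via classical--quantum channels}, preprint, 2026.

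\bibitem{BS1} A. Bondarenko and K. Seip, \emph{Large greatest common divisor sums and extreme values of the Riemann zeta function}, Duke Math. J. \textbf{166} (2017), 1685--1701.

\bibitem{BS2} A. Bondarenko and K. Seip, \emph{Note on the resonance method for the Riemann zeta function}, in 50 Years with Hardy Spaces, Birkh\"auser, 2018, 121--139.

\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, \emph{Sommes de G\'al et applications}, Proc. Lond. Math. Soc. \textbf{119} (2019), 104--134.

\bibitem{DW} Z. Dong and B. Wei, \emph{On large values of $|\zeta(\sigma+it)|$}, preprint, 2021.

\bibitem{FT} J. Friedman and J.-P. Tillich, \emph{Generalized Alon--Boppana theorems and error-correcting codes}, SIAM J. Discrete Math. \textbf{19} (2005), 700--718.

\bibitem{GS} A. Granville and K. Soundararajan, \emph{Extreme values of $|\zeta(1+it)|$}, in The Riemann Zeta Function and Related Themes, Ramanujan Math. Soc., 2006, 65--80.

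\bibitem{HW} P. Hausladen and W. K. Wootters, \emph{A `pretty good' measurement for distinguishing quantum states}, J. Modern Opt. \textbf{41} (1994), 2385--2390.

\bibitem{Hi} T. Hilberdink, \emph{An arithmetical mapping and applications to $\Omega$-results for the Riemann zeta function}, Acta Arith. \textbf{139} (2009), 341--367.

\bibitem{Ho} A. S. Holevo, \emph{Bounds for the quantity of information transmitted by a quantum communication channel}, Problems Inform. Transmission \textbf{9} (1973), 177--183.

\bibitem{La} Y. Lamzouri, \emph{On the distribution of extreme values of zeta and $L$-functions in the strip $1/2<\sigma<1$}, Int. Math. Res. Not. (2011), 5449--5503.

\bibitem{Le} N. Levinson, \emph{$\Omega$-theorems for the Riemann zeta-function}, Acta Arith. \textbf{20} (1972), 317--330.

\bibitem{LR} M. Lewko and M. Radziwi\l\l, \emph{Refinements of G\'al's theorem and applications}, Adv. Math. \textbf{305} (2017), 280--297.

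\bibitem{Li} E. H. Lieb, \emph{Convex trace functions and the Wigner--Yanase--Dyson conjecture}, Adv. Math. \textbf{11} (1973), 267--288.

\bibitem{Mc} C. A. McCarthy, \emph{$c_p$}, Israel J. Math. \textbf{5} (1967), 249--271.

\bibitem{MRRW} R. J. McEliece, E. R. Rodemich, H. Rumsey, and L. R. Welch, \emph{New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities}, IEEE Trans. Inform. Theory \textbf{23} (1977), 157--166.

\bibitem{Mo} H. L. Montgomery, \emph{Extreme values of the Riemann zeta function}, Comment. Math. Helv. \textbf{52} (1977), 511--518.

\bibitem{ON} T. Ogawa and H. Nagaoka, \emph{Strong converse to the quantum channel coding theorem}, IEEE Trans. Inform. Theory \textbf{45} (1999), 2486--2489.

\bibitem{OAI} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, preprint, 2026.

\bibitem{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008), 467--486.

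\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\bibitem{V} S. M. Voronin, \emph{Lower bounds in Riemann zeta-function theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{52} (1988), 882--892.

\end{thebibliography}

\end{document}
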